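\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\T{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\ov}{\overline}
\newcommand{\cB}{\mathcal B}\newcommand{\cN}{\mathcal N}\newcommand{\cA}{\mathcal A}
\newcommand{\cX}{\mathcal X}\newcommand{\cW}{\mathcal W}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title[Unbounded Sobolev orbits for the cubic NLS]{Unbounded Sobolev orbits for the cubic nonlinear Schr\"odinger equation on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

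\begin{abstract}
For every $1<\sigma<2$ we construct solutions of the defocusing cubic nonlinear Schr\"odinger equation on $\T^2$, with arbitrarily small data in $H^\sigma$, whose $H^\sigma$ norm tends to infinity as $t\to+\infty$. In this range of regularity, this answers a question of Bourgain. The result carries over to $\T^d$ for all $d\geq2$.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Motivation}
Sun and Tzvetkov \cite{ST} proved that smooth Gaussian measures are quasi-invariant under the energy critical nonlinear Schr\"odinger equation (NLS) on $\T^3$, and noted that their proof covers the cubic equation on $\T^2$ and $\T^3$; see also \cite{TV}. Such results describe the flow out of equilibrium, on finite time intervals, in spaces $H^\sigma$ with $\sigma>1$ whose norm is not controlled by the conservation laws. Behind them lies a question about infinite times. Can a solution actually leave every bounded set of $H^\sigma$? Bourgain \cite{B00} asked this for the cubic NLS on tori of dimension at least two.

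Polynomial upper bounds on the growth go back to \cite{B96,St}; see also \cite{PTV}. In the other direction, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} found solutions on $\T^2$ whose norm is first arbitrarily small and later arbitrarily large, and Guardia and Kaloshin \cite{GuK} estimated the time this takes. Each of these solutions is only known to grow by a finite factor. Hani \cite{H} showed that an unbounded orbit would follow if the instability could be repeated near a rich enough family of solutions. He proved instability near plane waves, and Guardia, Hani, Haus, Maspero and Procesi \cite{GHHMP} proved it near finite gap tori, in both cases for $0<\sigma<1$. Unbounded orbits are known on $\R\times\T^d$, $d\geq 2$ \cite{HPTV}, and for the cubic Szeg\H o equation \cite{GG}. To our knowledge none was known for the defocusing cubic NLS on $\T^2$ or $\T^3$, for any $\sigma>1$.

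\subsection{Main result}
Let $\T=\R/2\pi\Z$. The equation
\begin{equation}\label{NLS}
i\partial_tu+\Delta u=|u|^2u,\qquad (t,x,y)\in\R\times\T^2,
\end{equation}
is globally well-posed in $H^\sigma(\T^2)$ for $\sigma\geq1$ \cite{B93}.

\begin{thm}\label{main}
Let $1<\sigma<2$ and $\eta>0$. There is a solution $u\in C(\R;H^\sigma(\T^2))$ of \eqref{NLS} such that
\[
\|u(0)\|_{H^\sigma}<\eta,\qquad \lim_{t\to+\infty}\|u(t)\|_{H^\sigma}=+\infty .
\]
\end{thm}

As in \cite{H}, we superpose infinitely many wave packets at increasing frequencies $N$, with amplitudes $\eps\sim N^{-\sigma}$. There are two obstacles. First, the earlier packets shift the time frequencies of the new one by amounts of order $N^{-2}$. When $\sigma>1$ this exceeds the rate $\eps^2$ of the four wave interactions used in \cite{CKSTT}. Second, the earlier packets have to be controlled for all later times.

To overcome the first obstacle we use a finite gap background depending only on $x$. Such backgrounds were studied in \cite{MP,GHHMP} under non resonance conditions. We choose instead a \emph{resonant} one. It induces \emph{three} wave interactions between the high modes, at the rate $\eps\gg N^{-2}$. To overcome the second obstacle we find, in the three wave system, an orbit along which the norm grows and which converges exponentially to a state depending only on $x$. Its set of frequencies is built on the generations of rectangles of \cite{CKSTT}, and its dynamics is a perturbed Toda lattice. Thus each packet, once it has grown, becomes part of a new finite gap solution, and the construction can be repeated.

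Let us state the limits of the result. The condition $\sigma<2$ is the inequality $\eps\gg N^{-2}$, and we do not obtain smooth data. We get no rate of growth, and we say nothing about typical data for the Gaussian measures of \cite{ST}. The proof uses the integrability of the one dimensional cubic equation, so it does not cover the quintic one.

\subsection{Applications}
A solution on $\T^2$ is also a solution on $\T^d$ which does not depend on the other variables.

\begin{cor}
Theorem~\ref{main} holds for the defocusing cubic NLS on $\T^d$, for every $d\geq2$.
\end{cor}

The proof also identifies the asymptotic state.

\begin{cor}\label{cor2}
Let $1<\sigma_0<\sigma$. The solution in Theorem~\ref{main} can be chosen so that $\|u(t)-q_\infty(t)\|_{H^{\sigma_0}}\to0$ as $t\to+\infty$, where $q_\infty$ is a solution independent of $y$ and almost periodic with values in $H^{\sigma_0}$.
\end{cor}

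The paper is organized as follows. Section~\ref{s2} introduces resonant finite gap solutions and states two key propositions. Section~\ref{s3} deduces Theorem~\ref{main} and Corollary~\ref{cor2} from them. Section~\ref{s4} constructs the orbit of the three wave system. Section~\ref{s5} collects the averaging tools and the a priori bounds. Section~\ref{s6} treats the linearized equation and Section~\ref{s7} the nonlinear one. The statements concerning only the one dimensional equation are proved in the Appendix.

\section{Resonant finite gap solutions and the key propositions}\label{s2}

Integrals over tori are normalized. We write $\|\cdot\|$ for the $L^2$ or $\ell^2$ norm, $\langle f,g\rangle=\int f\bar g$, and $h^s$ for the space of Fourier coefficients of $H^s(\T)$. Frequencies are written $k=(k_x,k_y)$, and $n\in\Z$ is identified with $(n,0)$. Multiplication by $e^{2i\|u\|^2t}$ turns \eqref{NLS} into
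\begin{equation}\label{gNLS}
i\partial_tu+\Delta u=\cN(u):=(|u|^2-2\|u\|^2)u .
\end{equation}
From now on, solutions are solutions of \eqref{gNLS}.

\subsection{Birkhoff coordinates}
We use the following known result. Parts (i) and (ii) are in \cite{GK}, and (iii) is in \cite{KST}.

\begin{thm}\label{birk}
There is a symplectic map $\Psi:\ell^2(\Z)\to L^2(\T)$, with inverse $\cB$, such that:
\begin{itemize}
\item[(i)] For every integer $s\geq0$, $\Psi$ is a real analytic diffeomorphism from $h^s$ onto $H^s(\T)$. Moreover $\Psi(0)=0$ and $d\Psi(0)z=\sum z_ne^{inx}$.
\item[(ii)] With $I_n=|z_n|^2$, the mass and momentum of $\Psi(z)$ are $\sum I_n$ and $\sum nI_n$. The Hamiltonians of the one dimensional cubic NLS and of the modified KdV equation $q_t+q_{xxx}=3|q|^2q_x$ are real analytic functions of the actions $I=(I_n)$.
\item[(iii)] The maps $\Psi-d\Psi(0):h^1\to H^2$ and $\cB-d\cB(0):H^1\to h^2$ are real analytic.
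\end{itemize}
\end{thm}

Hence the solutions independent of $y$ are given by
\[
q(t)=\Psi(z(t)),\qquad z_n(t)=e^{-i\omega_nt}z_n(0),\qquad \omega_n=n^2+\lambda_n(I).
\]

\begin{lem}\label{freq}
There is $r_0>0$ such that the $\lambda_n$ are holomorphic and bounded, uniformly in $n$, for $\|I\|_{\ell^1}<4r_0^2$. One has $\lambda_n(0)=0$ and $\partial_{I_m}\lambda_n(0)=-\delta_{nm}$. Moreover, uniformly for $z$ in compact subsets of $h^1$,
\begin{equation}\label{gain}
d\Psi(z)-d\Psi(0):h^s\to H^{s+1},\qquad d\cB(\Psi(z))-d\cB(0):H^s\to h^{s+1}
\end{equation}
are bounded for $-2\leq s\leq1$.
\end{lem}

We decrease $r_0$ so that $\Psi$ and $\cB$ have bounded first and second derivatives on the $\ell^2$ and $L^2$ balls of radius $r_0$.

\subsection{Resonant solutions}
Let $\ell^*\in\Z^\Z$ equal $1$ at the sites $1,2,6$, equal $-1$ at the sites $4,5$, and vanish elsewhere. Then $\sum\ell^*_n=1$ and $\sum n\ell_n^*=\sum n^2\ell^*_n=0$.

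\begin{definition}\label{def}
A solution $q=\Psi(z)$ with $\|z\|<r_0$ is \emph{resonant} if the support $S$ of its actions $I$ is finite and contains $\{1,2,4,5,6\}$, and if:
\begin{itemize}
\item[(R1)] $\ell^*\cdot\lambda(I)=0$, and $\ell\cdot\lambda(I)\notin\Z$ for all $\ell\in\Z^S\setminus\Z\ell^*$;
\item[(R2)] $\det(\partial_{I_m}\lambda_n(I))_{n,m\in S'}\neq0$ for every finite $S'\supset S$;
\item[(R3)] the time average $c$ of $\int q(t,x)\,dx$ is not zero.
\end{itemize}
\end{definition}

For such a solution set $Q(\theta)=\Psi((\sqrt{I_n}e^{i\theta_n})_{n\in S})$, so that $q(t)=Q(\theta^0-\omega t)$. The function $Q$ is smooth in $(\theta,x)$. Since mass and momentum generate phase rotations and translations,
\begin{equation}\label{Qexp}
Q(\theta)(x)=\sum_{\ell\in\Z^S,\ \sum\ell_n=1}Q_\ell\, e^{i\ell\cdot\theta}e^{i(\sum n\ell_n)x}.
\end{equation}
By (R1), the only term with $\ell\cdot\omega\in\Z$ is $\ell=\ell^*$, and $c=Q_{\ell^*}e^{i\ell^*\cdot\theta^0}$.

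\begin{prop}\label{exist}
There are resonant solutions with arbitrarily small $H^2$ norm.
\end{prop}

\subsection{One step of the construction}
Fix $1<\sigma_0<\sigma<2$ and set
\[
\|U\|_*=\sup_{t\geq0}\Big(\|U(t)\|_{H^{\sigma_0}}+\frac{\|U(t)\|_{H^\sigma}}{1+t}\Big).
\]
Let $\cX_N$ be the set of solutions $U\in C([0,\infty);H^\sigma)$ which are $2\pi/N$ periodic in $y$ and satisfy $\|U\|_*<\infty$. It is a complete metric space for this norm.

\begin{prop}\label{step}
Let $q$ be resonant, let $N_0\in\N$ and let $K,\eta>0$. There exist a multiple $N$ of $N_0$, a resonant solution $\tilde q$, an open neighborhood $\mathcal O$ of $\tilde q$ in $\cX_N$ and a continuous map $\cA:\mathcal O\to\cX_N$ such that:
\begin{itemize}
\item[(a)] $\inf_t\|\tilde q(t)\|_{H^\sigma}>K$;
\item[(b)] $\|\cA(\tilde q)-q\|_*<\eta$;
\item[(c)] $\|\cA(U)(t)-U(t)\|_{H^\sigma}\to0$ as $t\to+\infty$, for every $U\in\mathcal O$.
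\end{itemize}
\end{prop}

Thus $\cA(\tilde q)$ starts close to $q$ in $H^\sigma$ and converges to the large solution $\tilde q$, and this connection survives when $\tilde q$ is perturbed. Sections~\ref{s4}--\ref{s7} prove Proposition~\ref{step}.

\section{Proof of the main result assuming the key propositions}\label{s3}

Let $q_0$ be resonant with $\|q_0(0)\|_{H^\sigma}<\eta/2$. Let $N_0=1$ and let $\mathcal F_0$ be the identity of $\cX_1$. Suppose that we have a resonant solution $q_j$ and a continuous map $\mathcal F_j$, from an open neighborhood of $q_j$ in $\cX_{N_j}$ to $\cX_1$, which has property (c). Set $U_j=\mathcal F_j(q_j)$.

For $j\geq1$ suppose also that $\inf_t\|q_j(t)\|_{H^\sigma}>j$. The orbit of $q_j$ is precompact in $H^\sigma$, so the same inequality holds for a fixed finite Fourier truncation. Hence there is $\eta_j>0$ such that
\begin{equation}\label{lower}
\inf_t\|f-q_j(t)\|\leq\eta_j\quad\Longrightarrow\quad\|f\|_{H^\sigma}\geq j .
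\end{equation}
Apply Proposition~\ref{step} to $q_j$ and $N_j$, with $K=j+1$. This gives $N_{j+1}$, $q_{j+1}$ and $\cA_{j+1}$. Since $\cX_{N_{j+1}}\subset\cX_{N_j}$, by (b) we can ensure that $\cA_{j+1}(q_{j+1})$ lies in the domain of $\mathcal F_j$ and that
\[
\|\mathcal F_j(\cA_{j+1}(q_{j+1}))-U_j\|_*\leq2^{-j-2}\min(\eta,\eta_1,\dots,\eta_j).
\]
Then $\mathcal F_{j+1}=\mathcal F_j\circ\cA_{j+1}$ is defined and continuous near $q_{j+1}$, and the induction continues.

The sequence $U_j$ converges in $\cX_1$ to a solution $u$ with $\|u(0)\|_{H^\sigma}<\eta$ and $\|u-U_j\|_*\leq\eta_j/2$. By (c), $U_j(t)-q_j(t)\to0$. So \eqref{lower} gives $\|u(t)\|_{H^\sigma}\geq j$ for all large $t$. This proves Theorem~\ref{main}.

Since $q_{j+1}-q_j$ is almost periodic,
\[
\sup_t\|q_{j+1}-q_j\|_{H^{\sigma_0}}=\limsup_{t\to+\infty}\|q_{j+1}-q_j\|_{H^{\sigma_0}}\leq\|U_{j+1}-U_j\|_* .
\]
Hence $q_j$ converges uniformly to an almost periodic solution $q_\infty$, and $u(t)-q_\infty(t)\to0$ in $H^{\sigma_0}$. The two solutions have the same mass, so we may return to \eqref{NLS}. This proves Corollary~\ref{cor2}.\qed

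\section{The three wave system}\label{s4}

A \emph{triad} consists of nonzero vectors $k,l,m$ with $k+l=m$ and $k\cdot l=0$. A finite set $\Lambda\subset\Z^2\setminus\{0\}$ is \emph{closed} if every triad with two members in $\Lambda$ is contained in $\Lambda$. On such a set we consider
\begin{equation}\label{3w}
\frac{da_m}{d\tau}=\sum_{\{k,l\}:\ k+l=m,\ k\cdot l=0}a_ka_l-\sum_{l:\ l\cdot m=0}a_{m+l}\bar a_l,\qquad m\in\Lambda .
\end{equation}
Let $\Lambda_0=\{m\in\Lambda:m_y=0\}$ and $|a|_\sigma^2=\sum|m|^{2\sigma}|a_m|^2$.

\begin{prop}\label{orbit}
For every $L>0$ there are a closed set $\Lambda$, a number $0<\delta<\frac1{100}$, a real vector $a^\infty$ supported on $\Lambda_0$ and a solution $a^*$ of \eqref{3w} on $[0,\infty)$ such that:
\begin{itemize}
\item[(i)] $m_x\neq0$ and $m+m'\neq0$ for $m,m'\in\Lambda$, and $n'(n-n')$ is not a square for distinct $n,n'\in\Lambda_0$;
\item[(ii)] $\delta\leq|a_n^\infty|\leq1$ for $n\in\Lambda_0$, and $|a^*(\tau)-a^\infty|\lesssim e^{-3\delta\tau/4}$;
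\item[(iii)] $|a^\infty|_\sigma> L|a^*(0)|_\sigma$.
\end{itemize}
\end{prop}

\subsection{The set of frequencies}
Fix a large integer $M$. We first construct vectors, called modes, whose components are rational linear forms in variables $X=(X_\iota)_{\iota\in\{0,1\}^M}$.

Each generation $j=0,\dots,M$ has $2^M$ modes, indexed by $\iota$. Generation $0$ consists of the vectors $(X_\iota,0)$. For $j<M$, pair the modes of generation $j$ whose indices differ only in the digit $j+1$. By induction, the two \emph{parents} $\mu,\nu$ in a pair depend on disjoint groups of $2^j$ variables. For each pair we choose a rational slope $\zeta\neq0$ and write
\[
[\alpha,\beta]=\frac{\alpha\,(1,\zeta)+\beta\,(\zeta^2,-\zeta)}{1+\zeta^2},\qquad\text{so that}\qquad
[\alpha,\beta]\cdot[\alpha',\beta']=\frac{\alpha\alpha'+\zeta^2\beta\beta'}{1+\zeta^2}
\]
and $[\alpha,\alpha]=(\alpha,0)$. Then $\mu=[\alpha_1,\alpha_2]$ and $\nu=[\alpha_3,\alpha_4]$, where
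\[
\alpha_1=\mu_x+\zeta\mu_y,\quad\alpha_2=\mu_x-\mu_y/\zeta,\quad\alpha_3=\nu_x+\zeta\nu_y,\quad\alpha_4=\nu_x-\nu_y/\zeta .
\]
The \emph{children} $[\alpha_1,\alpha_4]$ and $[\alpha_3,\alpha_2]$ belong to generation $j+1$ and inherit the two indices. The \emph{block} of the pair is the set of all nonzero $[\alpha,\beta]$ with $\alpha,\beta\in\{0,\alpha_1,\dots,\alpha_4\}$. It contains the triads
\begin{equation}\label{designed}
[\alpha_i,0]+[0,\alpha_{i'}]=[\alpha_i,\alpha_{i'}].
\end{equation}
The modes are the elements of all blocks. If $j=0$, then $\alpha_1=\alpha_2$ and $\alpha_3=\alpha_4$ are two of the variables. If $j\geq1$, the forms $\alpha_1,\dots,\alpha_4$ are linearly independent, because by induction the two components of each child are.

We treat the pairs one at a time, generation by generation. We claim that all but finitely many $\zeta$ preserve the following properties.
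\begin{itemize}
\item[(P1)] For distinct modes $v,k$, the polynomials $v_x$, $v\pm k$, $v\cdot k$ and $v\cdot(k-v)$ in $X$ are nonzero, except for the orthogonality relations given by \eqref{designed}.
\item[(P2)] The modes on the horizontal axis are pairwise non proportional linear forms.
\end{itemize}

Consider first two modes of the new block. A quadratic form $\alpha\alpha'+\zeta^2\beta\beta'$ in the independent variables $\alpha_i$ vanishes for at most two $\zeta$, unless $\alpha\alpha'=\beta\beta'=0$. The latter case gives exactly \eqref{designed}. The conditions on $v\pm k$ are clear.

Next let $v=[\alpha,\beta]$ be a new mode and let $k\neq\mu,\nu$ be an earlier one. It is enough to show that $v_x$, $v\cdot k$ and $v\cdot(k-v)$ are not constant in $\zeta$; then neither are $v\pm k$ and $k\cdot(v-k)$. Write $\mathbf k=k_x+ik_y$. At $\zeta=i$ we have $\alpha_1=\alpha_2=\boldsymbol\mu$ and $\alpha_3=\alpha_4=\boldsymbol\nu$. There are two cases.

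If $\alpha\neq\beta$ at $\zeta=i$, the residues of the three functions at this point are nonzero multiples of
\[
\alpha-\beta,\qquad(\alpha-\beta)\mathbf k,\qquad(\alpha-\beta)(\mathbf k-\alpha-\beta).
\]
The first two are nonzero. The last vanishes only if $k\in\{\mu,\nu,\mu+\nu\}$. But $\mu+\nu$ is not an earlier mode, since it depends on both groups of variables.

Otherwise $j\geq1$ and, up to exchanging the parents, $v$ is one of $(\alpha_1,0)$, $(\alpha_2,0)$ and $(\alpha_1+\alpha_2,0)-\mu$. Then $v_y$ is constant in $\zeta$ and $v_x$ is not. The claim follows because $k_x\neq0$.

Finally, the new modes on the axis are the $(\alpha_i,0)$ with $j\geq1$. They are independent, and their directions in the space of linear forms vary with $\zeta$. This gives (P2).

We impose one more open condition on each slope. At the point $X^0=(1,0,\dots,0)$ at most one parent in each pair is nonzero, and the children are its projections on two orthogonal lines. Choose $\zeta$ so that each projection carries less than $2/3$ of its squared length. Then at $X^0$ the sum of $|m|^{2\sigma}$ equals $1$ on generation $0$ and is at most $(2/3)^{M(\sigma-1)}$ on generation $M$. For $M$ large, the ratio of the two sums exceeds $4L^2$ on an open cone of values of $X$.

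Choose $X$ in this cone, in a sublattice on which all modes are integer vectors. The zeros of the nonzero polynomials in (P1), and of the nonzero forms $v_y$, have density zero. So do the points where some $n'(n-n')$ is a square. Indeed, $n'$ and $n-n'$ are independent forms by (P2), and in a ball of radius $R$ each nonzero value of $n'$ allows only $O(\sqrt R)$ values of $n-n'$. Avoiding these points, we obtain a closed set $\Lambda$ which satisfies (i) and whose only triads are \eqref{designed}.

\subsection{Reduction to a perturbed Toda lattice}
Give all modes of generation $j$ the real amplitude $(-1)^jA_j$. In a block with parents in generation $j\geq1$, put $\varsigma=(-1)^j$ and assign the other amplitudes as follows:
\[
\begin{array}{ll}
{[\alpha_i,0]}:\ b_j\ \ (i\text{ odd}),\quad d_j\ \ (i\text{ even}),\qquad &{[0,\alpha_i]}:\ \varsigma d_j\ \ (i\text{ odd}),\quad\varsigma b_j\ \ (i\text{ even}),\\[2pt]
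{[\alpha_i,\alpha_i]}:\ \varsigma(P_j+\delta)/2,&{[\alpha_i,\alpha_{i\pm2}]}:\ \varsigma(P_j-\delta)/2,\\[2pt]
{[\alpha_i,\alpha_{i'}]}:\ \varsigma D_j/2\ \ (i\text{ even},\ i'\text{ odd}).
\end{array}
\]
For $j=0$ give the four modes $[\alpha_i,0]$, $[0,\alpha_i]$ the amplitude $b_0$, and set $d_0=P_0=D_0=0$. This ansatz is preserved by \eqref{3w}. In the reversed time $s=-\tau$, and with $b_{-1}=b_M=0$, the system becomes
\begin{equation}\label{toda}
\begin{gathered}
\dot A_j=b_{j-1}^2-b_j^2,\qquad\dot b_j=(A_j-A_{j+1})b_j+P_jd_j,\\
\dot d_j=P_jb_j+D_jd_j,\qquad\dot P_j=-2b_jd_j,\qquad\dot D_j=-2d_j^2 .
\end{gathered}
\end{equation}
Without the terms $P_jd_j$, the first line is the finite Toda lattice \cite{Mo}.

Let $a^\infty$ correspond to the equilibrium where $A_0=1$, $P_j=\delta$ for $j\geq1$, and all other variables vanish. It is supported on $\Lambda_0$, with entries $1$ and $\pm\delta$. Its strong unstable manifold for \eqref{toda} is tangent to the direction $b_0$ (eigenvalue $1$) and to the directions $b_j=d_j$ (eigenvalue $\delta$). Every orbit on this manifold satisfies (ii).

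Consider such an orbit. The quantities
\[
2d_j^2+P_j^2+D_j^2=\delta^2\quad(j\geq1),\qquad\sum_j\big(A_j^2+b_j^2+\tfrac12P_j^2\big)
\]
are conserved. The sums $\Sigma_j=\sum_{i>j}A_i$ satisfy $\dot\Sigma_j=b_j^2$. Therefore $\int b_j^2\,ds\lesssim1$ and $\int d_j^2\,ds\leq\delta$, with constants depending only on $M$. As $s\to+\infty$, $b_j\to0$ and $A_j$ converges. Moreover
\[
\frac d{ds}\sum_j\big(A_j^3+\tfrac32b_j^2(A_j+A_{j+1})\big)=3\sum_jP_jb_jd_j(A_j+A_{j+1}),
\]
and the integral of the right hand side is $O(\delta^{3/2})$. At $s=+\infty$ both $\sum A_j^2$ and $\sum A_j^3$ thus equal $1+O(\delta)$. So one $A_j(+\infty)$ is $1+O(\delta)$ and the others are $O(\sqrt\delta)$. We call this $j$ the destination of the orbit.

For small $\delta$ we show by induction that there is an orbit with destination $j$ on which $b_i=d_i=0$ for $i\geq j$. For $j=0$ take the equilibrium. Given such an orbit with $j<M$, choose $s_0$ with $\Sigma_{j-1}(s_0)>0.9$. Perturb the orbit slightly on the unstable manifold, so that $(b_j,d_j)\neq0$ while $b_i=d_i=0$ for $i>j$.

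After possibly changing the sign of $(b_j,d_j)$, we have $0\leq d_j\leq2b_j$ for very negative $s$. For a small perturbation this persists up to $s_0$. This is trivial if $j=0$. If $j\geq1$, then $P_j-\delta$, $D_j$ and $\Sigma_j$ are as small as we wish on $(-\infty,s_0]$, and $A_j-A_{j+1}=\Sigma_{j-1}-2\Sigma_j\geq-2\Sigma_j$. So the vector field points inward on both edges of the cone.

Suppose that the destination of the perturbed orbit is not $j+1$. Then $\Sigma_j=O(\sqrt\delta)$ at all times, by monotonicity, and so $A_j-A_{j+1}\geq0.8$ for $s\geq s_0$. Since $|P_j|,|D_j|\leq\delta$, the cone $|d_j|\leq2b_j$ is then invariant, and $\dot b_j\geq0.7b_j$ in it. This contradicts the boundedness of $b_j$.

We have found an orbit with destination $M$. At a late time $s$, it has $A_M=1+O(\delta)$ and all other variables are $O(\sqrt\delta)$. We take this time as $\tau=0$. Then (iii) holds for small $\delta$, and Proposition~\ref{orbit} is proved.\qed

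\subsection{The hyperbolic modes}
Let $\Gamma$ be the finite set of $k\in\Z^2$ with $k_y\neq0$ and $k\cdot(n-k)=0$ for some $n\in\Lambda_0$. This $n=n(k)$ is unique, and $k^*=n-k$ also belongs to $\Gamma$. Let $\Gamma_+=\{k\in\Gamma:k_y>0\}$. By closedness, $k\in\Lambda$ if and only if $k^*\in\Lambda$. Since $k_x(n-k_x)=k_y^2$, property (i) gives
\begin{equation}\label{Gam}
k_x\notin\Lambda_0\cup\{0\}\qquad\text{for all }k\in\Gamma .
\end{equation}

\section{Preliminaries for the averaging estimates}\label{s5}

\subsection{The setting}
Fix $q,N_0,K,\eta$ as in Proposition~\ref{step}, and keep the notation $S,I,\omega,Q,\theta^0,c$. By a constant phase rotation we may assume that $c=-i|c|$. Use Proposition~\ref{orbit} to choose $\Lambda$, $a^*$ and $\kappa>0$ with
\begin{equation}\label{kappa}
\kappa|a^*(0)|_\sigma<\eta/2,\qquad\kappa|a^\infty|_\sigma>K .
\end{equation}
Let $N\to\infty$ along the multiples of $N_0$, and set
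\[
\eps=\kappa N^{-\sigma},\qquad\tau=2|c|\eps t,\qquad\gamma=\delta/2 .
\]
Note that $\eps N\to0$ and $\eps N^2\to\infty$. We regard functions of $t$ also as functions of the slow time $\tau$. A dot denotes $d/dt$ and a prime denotes $d/d\tau$. Constants may depend on $q,\Lambda,\delta,\kappa$. The $o(1)$ terms are uniform in time.

Set $E_k=e^{ik\cdot(x,y)-i|k|^2t}$ and $e_m=E_{Nm}$. For a function $g$ write $g[k]=\langle g,E_k\rangle$ and $g_m=g[Nm]$. We call $g$ \emph{transverse} if its frequencies in $y$ lie in $N\Z\setminus\{0\}$.

\begin{lem}\label{new}
For large $N$ there is a resonant solution $\tilde q=\Psi(\tilde z)$, with actions $\tilde I$ supported on $\tilde S=S\cup N\Lambda_0$, such that
\[
\tilde z_n(t)=(\sqrt{I_n}+O(\eps^2))e^{i(\theta_n^0-\omega_nt)}\quad(n\in S),\qquad\tilde z_{Nn}(0)=\eps(a_n^\infty+o(1))\quad(n\in\Lambda_0).
\]
Here the factors $\sqrt{I_n}+O(\eps^2)$ are positive constants.
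\end{lem}

Put $\tilde a_n=\eps^{-1}e^{iN^2n^2t}\tilde z_{Nn}$. By \eqref{gain}, $\tilde q=q+\eps\sum_{\Lambda_0}\tilde a_ne_n+o(\eps)$ in $L^2$. With \eqref{kappa}, this proves part (a) of Proposition~\ref{step}. By Theorem~\ref{birk}(iii), $\|\tilde q\|_{H^2}\lesssim\eps N^2$.

\subsection{Deterministic tools}
The periodic $L^4$ estimate in one dimension \cite{B93}, Minkowski's inequality and Duhamel's formula give, on intervals of length at most one,
\begin{equation}\label{Str}
\|g\|_{L^4_{t,x}L^2_y}\lesssim\|g\|_{L^\infty_tL^2}+\|(i\partial_t+\Delta)g\|_{L^\infty_tL^2}.
\end{equation}
For transverse $g$ we also have $\|g\|_{L^\infty_y}\lesssim N^{-1}\|\partial_yg\|_{L^2_y}$.

In the next two lemmas $\theta(t)$ is a Lipschitz path, $p=Q(\theta(t))$ and $V=2(|p|^2-\|p\|^2)$.

\begin{lem}\label{bloch}
Suppose that on $J=[t_1,t_2]$ we have $|\dot\theta+\omega|\leq\mathsf e\leq1$ and
\[
(i\partial_t+\Delta)W=VW+p^2\ov W+G,\qquad\|W\|+\|G\|\lesssim1 .
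\]
Then for $k_x\neq0$,
\[
\Big|W[k]\big|_{t_1}^{t_2}+i\int_JG[k]\,dt\Big|\lesssim\frac{1+\|G\|_{L^1(J\times\T^2)}+\mathsf e|J|}{|k_x|}+\frac{|J|}{k_x^2}.
\]
Moreover $\lambda_n(I)=O(n^{-2})$.
\end{lem}

\begin{proof}
Define smooth functions $\chi_1,\chi_2$ of $(\theta,x)$, with zero mean in $x$, by
\[
2i\partial_x\chi_1=V,\qquad2i\partial_x\chi_2=V\chi_1+i\omega\cdot\partial_\theta\chi_1-\partial_x^2\chi_1 .
\]
The second equation is solvable because $V\chi_1=i\partial_x(\chi_1^2)$. The function $\psi=E_k(1+\chi_1/k_x+\chi_2/k_x^2)$ satisfies $(i\partial_t+\Delta-V)\psi=O(k_x^{-2}+\mathsf e/|k_x|)$. Up to an error of this size,
\[
\frac d{dt}\langle W,\psi\rangle=-i\langle p^2\ov W+G,\psi\rangle .
\]
In the Fourier expansion of $\langle p^2\ov W,\psi\rangle$, the coefficient $\ov{W[l]}$ comes with the factor $e^{i(|k|^2+|l|^2)t}$. The derivatives of the $W[l]$ are bounded in $\ell^2$. So an integration by parts bounds the integral of this term by $C(1+|J|)|k|^{-2}$. This proves the estimate.

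For $n\notin S$, differentiate the one dimensional flow along $q$ in the direction $z_n$. The actions do not vary to first order. We get a solution $W$ with $p=q$, $G=0$ and $\mathsf e=0$. By \eqref{gain}, $W[n]=e^{-i\lambda_nt}+O(1/|n|)$. Thus $|e^{-i\lambda_nt}-1|\lesssim1/|n|+t/n^2$ for all $t>0$. If $\lambda_n\neq0$, take $t=\pi/|\lambda_n|$.
\end{proof}

In particular $\lambda_{Nn}(\tilde I)=O(N^{-2}+\eps^2)=o(\eps)$, so that $\tilde a_n'=o(1)$.

We call a function $g$ \emph{tame} if $\|g\|+\|(i\partial_t+\Delta)g\|\lesssim1$. We call a scalar $\alpha(t)$ \emph{slow} if $|\alpha|+|\dot\alpha|\lesssim1$ and its oscillation on unit intervals of $t$ is $o(1)$. We write $A\approx B$ if $\int(A-B)\,d\tau=o(1)$ on all intervals of $\tau$ of length at most one. Set
\[
\vartheta=\theta-\theta^0+\omega t,\qquad\varphi=\ell^*\cdot\vartheta .
\]

\begin{lem}\label{avg}
Assume that $|\dot\theta+\omega|\lesssim\eps$, that $g$ is tame and that $\alpha$ is slow.
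\begin{itemize}
\item[(a)] Fix $k,l\in\Z^2$. Let $(\Phi,m,\Omega)$ be either $(e_ke_l,\,k+l,\,|k|^2+|l|^2)$ or $(e_k\bar e_l,\,k-l,\,|k|^2-|l|^2)$. If $\Omega\neq|m|^2$, then $\alpha\langle p\Phi,g\rangle\approx0$. If $\Omega=|m|^2$, $m_x\neq0$ and $g_m$ is slow, then $\alpha\langle p\Phi,g\rangle\approx\alpha\,ce^{i\varphi}\bar g_m$. The same holds with $p$ and $ce^{i\varphi}$ conjugated.
\item[(b)] Let $n\in\Lambda_0$. Suppose that $g$ is transverse and that the $g[k]$ are slow, uniformly for $|k_x|\gtrsim N$. Then
\[
\alpha\int p\,e_n\bar g^2\approx\alpha\,ce^{i\varphi}\sum_{k\in\Gamma,\ n(k)=n}\bar g_k\bar g_{k^*}.
\]
\end{itemize}
\end{lem}

In (a), for $k,l,m\neq0$, the equality $\Omega=|m|^2$ means that these vectors form a triad.

\begin{proof}
For fixed integers $j,\Omega'$ and slow $\alpha$,
\begin{equation}\label{erg}
\alpha\,\hat p(t,j)e^{i\Omega't}\approx\mathbf 1_{j=\Omega'=0}\,\alpha\,ce^{i\varphi}.
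\end{equation}
Indeed, the series \eqref{Qexp} converges absolutely. By (R1), each of its other terms oscillates with a fixed nonzero frequency $\Omega'-\ell\cdot\omega$, up to $O(\eps)$.

Expand $p=\sum\hat p(t,j)e^{ijx}$. By rapid decay it suffices to treat each fixed $j$. In (a), the coefficient $\ov{g[Nm+j]}$ comes with the time frequency $N^2(|m|^2-\Omega)+2Nm_xj+j^2$. This tends to infinity unless $\Omega=|m|^2$ and $j=0$. We integrate by parts in the first case and use \eqref{erg} in the second.

In (b) we sum $\hat p(t,j)\ov{g[k]}\,\ov{g[l]}e^{i\Omega't}$ over $k+l=Nn+j$, where $\Omega'=|k|^2+|l|^2-N^2n^2$. By integration by parts and Cauchy--Schwarz, the terms with $|\Omega'|>R$ contribute $O(1/R)$. For fixed $R$ there are boundedly many other terms: $k_y\in N\Z$ is $O(N)$, and $k_x$ solves a quadratic equation. These terms satisfy $k_xl_x=k_y^2+O(N)$, hence $|k_x|,|l_x|\gtrsim N$, and \eqref{erg} applies. Only $j=\Omega'=0$ remains. In that case $k_x/N$ is a rational root of $X^2-nX+(k_y/N)^2$. It is therefore an integer, and $k\in N\Gamma$.
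\end{proof}

\subsection{A priori bounds}
Let $T$ be a slow time, and let $u$ be the solution with
\begin{equation}\label{final}
u(T)=\tilde q(T)+\eps\sum_{k\in\Gamma}\beta_ke_k(T),\qquad|\beta_k|\leq1 .
\end{equation}
It is smooth and $2\pi/N$ periodic in $y$. Write $u=u^0+v$ with $u^0=\int u\,dy$, and let $z=\cB(u^0)$. Then
\begin{equation}\label{zeq}
\begin{gathered}
\dot z_n=-i\big(n^2+\lambda_n(|z|^2)\big)z_n+F_n,\qquad F=d\cB(u^0)(-if),\\
f=2\Big(\int|v|^2dy-\|v\|^2\Big)u^0+\ov{u^0}\int v^2dy+\int|v|^2v\,dy,
\end{gathered}
\end{equation}
where $|z|^2=(|z_n|^2)_n$. From now on $\theta_n=\arg z_n$ for $n\in S$, with $\vartheta(T)=0$. We set
\[
h=u-p,\qquad w=\frac{\partial_yu}{\eps N},\qquad\rho=\|w\| .
\]
The amplitudes and the remainder are defined by
\[
a_m=\frac{u_m}\eps\ \ (m\in\Lambda\setminus\Lambda_0),\qquad a_n=\frac{e^{iN^2n^2t}z_{Nn}}\eps\ \ (n\in\Lambda_0),\qquad r=h-\eps\sum_{m\in\Lambda}a_me_m .
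\]
Thus $w_m=im_ya_m$. Finally let $Z_n=(|z_n|-|\tilde z_n|)e^{i\theta_n}$ for $n\in S$, let $Z_n=0$ on $N\Lambda_0$, and let $Z_n=z_n$ otherwise.

\begin{lem}\label{apriori}
Suppose that $\rho(\tau)\leq Be^{-\gamma(\tau-\tau_1)}$ on $[\tau_1,T]$. If $N\geq N(B)$, then on this interval
\begin{gather}
\|u\|_{H^2}\leq C_B\eps N^2,\qquad\|h\|+|\dot\theta+\omega|\leq C_B\eps,\qquad\|h\|_{L^\infty}\leq C_B\eps N,\label{ap1}\\
|\vartheta|+\eps^{-1}\|Z\|+\max_{n\in\Lambda_0}|a_n-\tilde a_n|\leq CB^2e^{-2\gamma(\tau-\tau_1)},\label{ap2}
\end{gather}
with $C$ independent of $B$. The functions $h/\eps$, $r/\eps$ and $w$ are tame, and
\begin{equation}\label{ap3}
\Big\|\int r\,dy\Big\|\leq C\|Z\|+o(\eps),\qquad r_m=o(\eps)\quad(m\in\Lambda).
\end{equation}
\end{lem}

\begin{proof}
We argue by continuity from $T$, assuming $\|u\|_{L^\infty}\leq\sup|Q|+1$. Then \eqref{Str} applies to $w$. On unit intervals of $t$ it gives
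\[
\|f\|_{L^2_{t,x}}\lesssim\|v\|_{L^4_{t,x}L^\infty_y}^2\lesssim\eps^2\sup\rho^2 .
\]
So the integral of $\|F\|\,dt$ between the slow times $\tau$ and $T$ is at most $C\eps B^2e^{-2\gamma(\tau-\tau_1)}$. By \eqref{zeq}, the same bound holds for the $\ell^2$ norm of $(|z_n|-|\tilde z_n|)_n$. By Lemma~\ref{freq}, it also holds for $\sup_n|\lambda_n(|z|^2)-\lambda_n(\tilde I)|$. Integrating the equations for $\vartheta$ and for $z_{Nn}-\tilde z_{Nn}$ gives \eqref{ap2}.

Expand $u^0=\Psi(z)$ around $\cB(p)$, which is at distance $O_B(\eps)$ from $z$. With \eqref{gain} this gives \eqref{ap3} and the bound on $\|h\|$. Since $\|f\|\lesssim\|v\|$, we get $|\dot\theta+\omega|\leq C_B\eps$. Thus $p$ solves \eqref{gNLS} up to $O_B(\eps)$, and tameness follows.

For the $H^2$ bound we use a variant of the modified energy of \cite{PTV} which is exactly conserved in one dimension. Let $\varrho=|u|^2$, $\mathsf j=\Im(\bar u\nabla u)$ and
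\[
\mathcal E=\|\Delta u-\varrho u\|^2+\|\mathsf j\|^2-\tfrac14\|\nabla\varrho\|^2-\tfrac12\int\varrho^3=\|\Delta u\|^2+O(1+\|\Delta u\|).
\]
This quantity is invariant under phase rotations, so we may compute with \eqref{NLS}. We have
\begin{gather*}
\varrho_t=-2\operatorname{div}\mathsf j,\qquad\partial_t\mathsf j_a=-2\partial_b\Re(\partial_a\bar u\,\partial_bu)+\tfrac12\partial_a(\Delta\varrho-\varrho^2),\\
\frac d{dt}\|\Delta u-\varrho u\|^2=\int\varrho_t\big(2|\nabla u|^2-\Delta\varrho+2\varrho^2\big).
\end{gather*}
Combining these identities and integrating by parts, we find
\begin{align*}
\dot{\mathcal E}&=4\int\Big(\partial_b\mathsf j_a\Re(\partial_a\bar u\,\partial_bu)-|\nabla u|^2\operatorname{div}\mathsf j\Big)\\
&=4\int\Big(2\Im(\bar u_yu_x)\Re(\bar u_xu_y)-2\Im(\bar uu_y)\Re(\bar u_{xx}u_y)-\Im(\bar uu_{xx})|u_y|^2\Big).
\end{align*}
Every term has two factors $u_y$. Since $\|u_x\|_{L^4}^2\lesssim\|u\|_{L^\infty}\|u_{xx}\|$, we get $|\dot{\mathcal E}|\lesssim\|u\|_{H^2}\|u_y\|_{L^4}^2$.

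Let $Y=\sup\|u\|_{H^2}/(\eps N^2)$. We have $\|u_y\|_{L^4_y}\lesssim\|u_y\|_{L^2_y}^{3/4}\|u_{yy}/N\|_{L^2_y}^{1/4}$. Applying \eqref{Str} to $u_y$ and $u_{yy}$ gives $\|u_y\|_{L^4_{t,x,y}}^2\lesssim\eps^2N^2Y^{1/2}\sup\rho^{3/2}$ on unit intervals. Summing over these intervals, $Y^2\lesssim1+B^{3/2}Y^{3/2}$, so $Y\leq C_B$. Finally $\|h\|_{L^\infty}\lesssim\|h\|^{1/2}\|h\|_{H^2}^{1/2}\leq C_B\eps N=o(1)$, which closes the continuity argument.
\end{proof}

\section{Averaging I: the linearized equation}\label{s6}

\subsection{A cone estimate}
Let $u$ be as in Lemma~\ref{apriori}, and let $W$ be a transverse solution of
\begin{equation}\label{lin}
(i\partial_t+\Delta)W=2(|u|^2-\|u\|^2)W+u^2\ov W .
\end{equation}
One example is $W=w$. Let $\Pi$ be the operator which removes the mean on $\T^2$. Then $W$ satisfies the equation of Lemma~\ref{bloch} with
\[
G=2\Pi(\bar ph+p\bar h+|h|^2)\,W+(2ph+h^2)\ov W .
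\]
Suppose that $\|W\|\lesssim1$ on an interval $[t_1,t_2]$ of slow length at most one. Then $\|G\|=o(1)$ and $\|G\|_{L^1(\T^2)}\lesssim\eps$. By Lemma~\ref{bloch}, the $W[k]$ with $|k_x|\gtrsim N$ are slow. Since $N^{-2}=o(\eps)$, the lemma also gives, for $m_x\neq0$,
\begin{equation}\label{I1}
W_m\big|_{t_1}^{t_2}=-2i\int_{t_1}^{t_2}\big\langle\Pi(\bar ph+p\bar h)\,W+ph\ov W,e_m\big\rangle\,dt+o(1).
\end{equation}

Next, $\frac d{dt}\|W\|^2=2\Im\int u^2\ov W^2$. The term $p^2\ov W^2$ oscillates with frequencies at least $N^2$, so its integral is $O(\eps^{-1}N^{-2})=o(1)$. On unit intervals we have
\begin{equation}\label{tri}
\iint|g_1g_2g_3|\leq\|g_1\|_{L^2_{t,x}L^\infty_y}\|g_2\|_{L^4_{t,x}L^2_y}\|g_3\|_{L^4_{t,x}L^2_y}.
\end{equation}
With \eqref{Str} and $\|h\|_{L^\infty}=o(1)$, this shows that $h^2\ov W^2$ also contributes $o(1)$. Thus
\begin{equation}\label{I2}
\|W\|^2\big|_{t_1}^{t_2}=4\Im\int_{t_1}^{t_2}\!\!\int ph\ov W^2\,dt+o(1).
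\end{equation}

For $k\in\Gamma_+$ and $n=n(k)$ define
\[
\xi_k=\frac1{\sqrt2}\Big(W_k+\frac{\tilde a_n}{|\tilde a_n|}\ov W_{k^*}\Big),\qquad\upsilon_k=\frac1{\sqrt2}\Big(W_k-\frac{\tilde a_n}{|\tilde a_n|}\ov W_{k^*}\Big).
\]
The vector $\xi=\xi(W)\in\C^{\Gamma_+}$ represents a real orthogonal projection of $W$. Let $W^c$ be the complementary part, so that $\|W\|^2=|\xi|^2+\|W^c\|^2$. Let $\mathsf D$ be the diagonal matrix with entries $\exp|a^\infty_{n(k)}|\geq e^\delta$.

\begin{lem}\label{cone}
Let $B$ be small and $N$ large, and let $[\tau_2,\tau]\subset[\tau_1,T]$ have length at most one. Then $\|W(\tau_2)\|\leq4\|W(\tau)\|$. If $\tau_2=\tau-1$, then
\begin{align*}
|\xi(\tau-1)-\mathsf D\xi(\tau)|&\leq(CB+o(1))\|W(\tau)\|,\\
\|W^c(\tau-1)\|^2&\leq\|W^c(\tau)\|^2+(CB+o(1))\|W(\tau)\|^2 .
\end{align*}
\end{lem}

\begin{proof}
Normalize $\sup\|W\|=1$ on the interval. By \eqref{ap2}, \eqref{ap3} and \eqref{tri}, we may replace $h$ by $\eps\sum_{\Lambda_0}\tilde a_ne_n$ in \eqref{I1} and \eqref{I2}, with an error $O(B)+o(1)$. We may later replace $\varphi$ by $0$ with the same error.

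Take $m=k\in\Gamma$ in \eqref{I1} and apply Lemma~\ref{avg}(a). The terms $\bar pe_nW$ and $p\bar e_nW$ could be resonant only if $k_x=n$ or $k_x=0$. This is excluded by \eqref{Gam}. The term $pe_n\ov W$ is resonant only for $n=n(k)$. Since $c=-i|c|$, we get $W_k'=-\tilde a_n\ov W_{k^*}$ in integrated form. We apply Lemma~\ref{avg}(b) to \eqref{I2}. Altogether, in integrated form and up to $O(B)+o(1)$,
\[
\xi_k'=-|a^\infty_{n(k)}|\xi_k,\qquad(\|W\|^2)'=2\sum_{k\in\Gamma_+}|a^\infty_{n(k)}|\big(|\upsilon_k|^2-|\xi_k|^2\big).
\]
The first two claims follow from Gronwall's inequality, since $|a_n^\infty|\leq1$. Subtracting the equation for $|\xi|^2$ from that for $\|W\|^2$ gives the last one.
\end{proof}

\subsection{Persistence of connections}
Fix $\gamma_0>0$ with $2\gamma_0<\gamma(1-\sigma/2)$. Given $\tau_2>0$, let $\cW$ be the space of continuous $H^\sigma$ valued functions on $\{\tau\geq\tau_2\}$ which are $2\pi/N$ periodic in $y$, with norm
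\[
\|W\|_\cW=\sup_{\tau\geq\tau_2}\big(e^{2\gamma_0\tau}\|W\|_{H^{\sigma_0}}+e^{\gamma_0\tau}\|W\|_{H^\sigma}\big).
\]
In this subsection $N$ is large and fixed. Constants $C_N$ may depend on $N$ but not on $\tau_2$.

\begin{lem}\label{inverse}
There is a linear operator $\mathcal R$ on $\cW$, of norm at most $C_N$, such that $W=\mathcal Rg$ solves $(i\partial_t+\Delta)W=d\cN(\tilde q)W+g$.
\end{lem}

\begin{proof}
The equation decouples according to $|k_y|$. For $k_y=0$, differentiate the flow in Birkhoff coordinates. The propagator over a time $t$ has norm at most $C_N(1+|t|)$ on $H^1$ and $H^2$, hence on $H^s$ for $1\leq s\leq2$. We solve by Duhamel's formula from $+\infty$.

For the transverse part we first work in $L^2$, with the weight $e^{\beta\tau}$, $\beta\in\{\gamma_0,2\gamma_0\}$. Apply Lemma~\ref{cone} with $u=\tilde q$ and $B=0$. At the times $\tau_2+j$ the equation takes the form
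\[
\xi^{(j)}=\mathsf D\xi^{(j+1)}+\mathsf E_jW^{(j+1)}+g_j,\qquad W^{c,(j)}=\mathsf C_jW^{c,(j+1)}+\mathsf E_j'W^{(j+1)}+g_j' .
\]
Here $\|\mathsf C_j\|\leq1$, the operators $\mathsf E_j,\mathsf E_j'$ have norm $o(1)$, and $g_j,g_j'$ are Duhamel terms. Solve the first recursion forward from $\xi^{(0)}=0$, and the second backward from infinity. Since $0<\beta<\delta$, this is a contraction in the weighted norm for large $N$. By uniqueness, the solution is the same for both weights, and the solution operator commutes with $|\partial_y|$.

It remains to recover the regularity in $x$. With $\tilde V=2(|\tilde q|^2-\|\tilde q\|^2)$ we have
\[
W(t)=i\int_t^\infty e^{i(t-t')\Delta}\big(\tilde VW+\tilde q^2\ov W+g\big)\,dt' .
\]
Consider the output frequency $k$ and the Fourier mode $j$ of $\tilde V$ or $\tilde q^2$. If $|j|>|k_x|$, we use the smoothness of $\tilde q$. Otherwise the time frequency is $2k_xj-j^2$ with $j\neq0$, or $|k|^2+|k-j|^2$. Both are at least $|k_x|$ in absolute value. Integrating by parts and using the equation, we get in the weighted norms
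\[
\|\langle\partial_x\rangle^sW\|\leq C_N\big(\|\langle\partial_x\rangle^{s-1}W\|+\|\langle\partial_x\rangle^sg\|\big).
\]
Use this first with $s=1$, and then with $s=\sigma_0$ or $s=\sigma$.
\end{proof}

\begin{lem}\label{persist}
Suppose that $u\in\cX_N$ is bounded in $H^2$ and that $\|u-\tilde q\|\leq C_Ne^{-\gamma\tau}$. Then there is a continuous map $\cA$, from a neighborhood of $\tilde q$ in $\cX_N$ to $\cX_N$, which satisfies $\cA(\tilde q)=u$ and part (c) of Proposition~\ref{step}.
\end{lem}

\begin{proof}
By interpolation, $W^0=u-\tilde q$ satisfies $\|W^0\|_\cW\to0$ as $\tau_2\to\infty$. Since $\sigma_0>1$, the tame product estimate gives $\|UW\|_\cW\leq C_N\|U\|_*\|W\|_\cW$, and $\cW$ is an algebra. Hence
\[
\mathcal Q(U,W)=\cN(U+W)-\cN(U)-d\cN(\tilde q)W
\]
is continuous with values in $\cW$. Near $(\tilde q,0)$, its Lipschitz constant in $W$ is at most $C_N(\|U-\tilde q\|_*+\|W\|_\cW)$. Fix $\tau_2$ large. For $U$ close to $\tilde q$, the contraction principle solves
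\[
W=W^0+\mathcal R\big(\mathcal Q(U,W)-\mathcal Q(\tilde q,W^0)\big).
\]
The solution depends continuously on $U$ and equals $W^0$ when $U=\tilde q$. The function $U+W$ solves \eqref{gNLS} for $\tau\geq\tau_2$. We extend it to $t\geq0$ by the flow, which is continuous on $H^\sigma$, and call it $\cA(U)$.
\end{proof}

\section{Averaging II: construction of the connecting solution}\label{s7}

To prove Proposition~\ref{step}, it remains to find $u$ as in Lemma~\ref{persist} with $\|u-q\|_*<\eta$.

\subsection{The shooting argument}
Fix a small $\rho_0>0$, independent of $N$. Then fix $\tau_0$ so large that $|a^*(\tau)-a^\infty|\leq\rho_0^2e^{-\gamma(\tau-\tau_0)}$ for $\tau\geq\tau_0$. Let $\xi^*$ be the value of $\xi$ at the time $\tau_0$ for the function $\sum_\Lambda im_ya^*_m(\tau_0)e_m$. Then $|\xi^*|<\rho_0$, and $\xi_k^*=0$ for $k\notin\Lambda$.

\begin{lem}\label{shoot}
For large $N$ and every $T\in\tau_0+\N$ there is a solution of the form \eqref{final} such that
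\begin{equation}\label{tail}
\xi(w)(\tau_0)=\xi^*,\qquad\rho(\tau)\leq10\rho_0e^{-\gamma(\tau-\tau_0)}\quad\text{on }[\tau_0,T].
\end{equation}
\end{lem}

\begin{proof}
Given $\xi^T$ with $|\xi^T|\leq\rho_0$, choose the $\beta_k$ so that $\xi(w)(T)=\xi^T$ and $w^c(T)=0$. We follow the solution backward through the times $\tau=T,T-1,\dots$. As long as $|\xi(\tau)|\leq\rho_0$, we claim that
\begin{equation}\label{ind}
\sup_{[\tau-1,\tau]}\rho\leq6|\xi(\tau)|,\qquad\|w^c(\tau-1)\|\leq|\xi(\tau-1)|,\qquad|\xi(\tau-1)|\geq e^\gamma|\xi(\tau)| .
\end{equation}
Indeed, suppose this holds at the previous steps. The first bound of Lemma~\ref{cone} and a continuity argument show that Lemma~\ref{apriori} applies on $[\tau-1,T]$ with $B=10\rho_0$. For small $\rho_0$ and large $N$, Lemma~\ref{cone} then gives \eqref{ind}. It also gives $\Re\langle\xi(\tau-1)-\xi(\tau),\xi(\tau)\rangle>0$ if $\xi^T\neq0$.

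Join the points $\xi(T),\xi(T-1),\dots$ by segments. The norm increases strictly along this path. Stop the path when it reaches the sphere of radius $\rho_0$ or the time $\tau_0$. By strict monotonicity, the endpoint is a continuous function of $\xi^T$. This function maps the closed ball to itself and is the identity on the sphere, so it is onto. In particular it takes the interior value $\xi^*$, necessarily at the time $\tau_0$. The decay of $\rho$ follows from \eqref{ind}.
\end{proof}

\subsection{The limit equations}
Take any sequence of these solutions with $N\to\infty$ and $T\to\infty$. Let $\rho^*=(\sum m_y^2|a_m^*|^2)^{1/2}$. Fix $B_1$ so that $\rho^*(\tau)$ and $10\rho_0e^{-\gamma(\tau-\tau_0)}$ are at most $\frac12B_1e^{-\gamma\tau}$ for $\tau\geq0$. Let $\tau_1\in[0,\tau_0]$ be minimal such that $\rho\leq B_1e^{-\gamma\tau}$ on $[\tau_1,T]$. Lemma~\ref{apriori} applies on this interval. Set
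\[
w^\flat=w-\sum_{m\in\Lambda}w_me_m,\qquad R=\|w^\flat\|,\qquad R_0=\eps^{-1}\|Z\|,\qquad\mathsf R^2=R^2+R_0^2 .
\]
By \eqref{zeq}, \eqref{I1} and \eqref{I2}, the increments of $a_m$, $w_k$ ($k\in\Gamma$), $\vartheta$, $R^2$ and $R_0^2$ on a slow interval of length $s\leq1$ are $O(s)+o(1)$. Pass to a subsequence along which $\tau_1$ converges and these functions converge locally uniformly. The limits are Lipschitz, and we denote them by the same letters. Note that $\tilde a_n\to a_n^\infty$.

\begin{lem}\label{limit}
The limits satisfy, almost everywhere,
\begin{align}
a_m'&=e^{-i\varphi}\sum a_ka_l-e^{i\varphi}\sum a_{m+l}\bar a_l+O(\mathsf R),\qquad\vartheta'=O(R_0),\label{L1}\\
w_k'&=-e^{i\varphi}a_{n(k)}\bar w_{k^*}+O(\rho\mathsf R)\qquad(k\in\Gamma\setminus\Lambda),\label{L2}\\
(R^2)'&=-2\sum_{k\in\Gamma\setminus\Lambda}\Re\big(e^{i\varphi}a_{n(k)}\bar w_k\bar w_{k^*}\big)+O(\rho\mathsf R^2),\label{L3}\\
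(R_0^2)'&=O(\rho\mathsf R^2).\label{L4}
\end{align}
The sums in \eqref{L1} are those of \eqref{3w}. For $\tau\geq\tau_0$ the constants do not depend on $\rho_0$.
\end{lem}

\begin{proof}
We first note that, on unit intervals of $t$,
\begin{equation}\label{small}
\|r\|_{L^2_{t,x}L^\infty_y}\lesssim\eps\sup\mathsf R+o(\eps),\qquad\|w^\flat\|_{L^4_{t,x}L^2_y}\lesssim\sup R+o(1).
\end{equation}
The first bound follows from \eqref{ap3}. For the second, $(i\partial_t+\Delta)w^\flat$ is a Fourier projection of $Vw+p^2\bar w+G$. The terms containing $w^\flat$, and $G$, are $O(R)+o(1)$ in $L^2$, and we use \eqref{Str}. The remaining terms are $w_mVe_m$ and $\bar w_mp^2\bar e_m$ with $m\in\Lambda$. Since $m_x\neq0$ and $V$ has zero mean, each of their Fourier modes oscillates against the free flow with a frequency tending to infinity. Their Duhamel integrals are therefore $o(1)$ in $L^\infty$.

\emph{The transverse modes.} Take $W=w$ in \eqref{I1} and \eqref{I2}, and substitute
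\[
h=\eps\sum_\Lambda a_me_m+r,\qquad w=\sum_\Lambda w_me_m+w^\flat .
\]
Besides $p$ or $\bar p$, each term has three factors, counting the test function in \eqref{I1}. Consider the terms with at least two factors $e_k,e_l$, where $k,l\in\Lambda$. A product $e_k\bar e_k$ does not contribute, because of $\Pi$ or because the third factor is transverse. For the other products, Lemma~\ref{avg}(a) and the closedness of $\Lambda$ show that only triads contained in $\Lambda$ survive. Since $w^\flat_m=0$ and $r_m=o(\eps)$ on $\Lambda$, the terms with exactly two such factors disappear.

For $m\in\Lambda\setminus\Lambda_0$ we are left with
\begin{equation}\label{wm}
w_m'=e^{-i\varphi}\sum_{\{k,l\}}(a_kw_l+a_lw_k)-e^{i\varphi}\sum_l(w_{m+l}\bar a_l+a_{m+l}\bar w_l)+O(\mathsf RR),
\end{equation}
where the error comes from products of $r$ and $w^\flat$. Substituting $w_m=im_ya_m$ gives \eqref{L1} for these $m$.

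For $k\in\Gamma\setminus\Lambda$, the modes of $h$ in $\Lambda_0$ give the main term of \eqref{L2}, as in Lemma~\ref{cone}. The factor $r$ gives $O(\rho\mathsf R)$. The modes of $h$ in $\Lambda\setminus\Lambda_0$ survive only against $w^\flat$, and give $O(\rho R)$.

In \eqref{I2}, the terms with three factors in $\Lambda$ give $-2\sum\Re(e^{i\varphi}a_{k+l}\bar w_k\bar w_l)$, summed over ordered orthogonal pairs. By \eqref{wm}, this equals $(\sum_\Lambda|w_m|^2)'+O(\rho\mathsf R^2)$, since the other terms of \eqref{wm} are skew-adjoint in $w$. By Lemma~\ref{avg}(b), the terms $a_ne_n(\ov{w^\flat})^2$ with $n\in\Lambda_0$ give the main term of \eqref{L3}. The remaining terms are $O(\rho\mathsf R^2)$ by \eqref{tri} and \eqref{small}. This proves \eqref{L3}.

\emph{The modes independent of $y$.} Let $v_\Lambda=\eps\sum_{\Lambda\setminus\Lambda_0}a_me_m$. By \eqref{small} and $\|h\|_{L^\infty}=o(1)$, on unit intervals we have
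\[
\|f-f_\Lambda\|_{L^2_{t,x}}\lesssim\eps^2(\rho R+o(1)),\qquad f_\Lambda=2p\,\Pi\!\int|v_\Lambda|^2dy+\bar p\int v_\Lambda^2\,dy .
\]
The operator $\Pi$ removes the diagonal terms, and $k+l\neq0$ on $\Lambda$. So $f_\Lambda$ is a finite sum of smooth functions multiplied by $e^{iNjx}$ with $j\neq0$. By \eqref{gain}, $d\cB(u^0)(-if_\Lambda)=-i\widehat{f_\Lambda}+o(\eps^2)$ in $\ell^2$, and the components of this vector in $S$ are $o(\eps^2)$.

Lemma~\ref{freq} gives $\lambda_n(|z|^2)-\lambda_n(\tilde I)=O(\eps R_0+\eps^2)$, uniformly in $n$. Also $\lambda_{Nn}(\tilde I)=o(\eps)$. Now \eqref{zeq} and Lemma~\ref{avg}(a) give \eqref{L1} for $m\in\Lambda_0$ and for $\vartheta$.

Finally, $\frac d{dt}\|Z\|^2=2\Re\langle F,Z\rangle$. The contribution of $f-f_\Lambda$ to $(R_0^2)'$ is $O(\rho RR_0)$. For $f_\Lambda$, apply Lemma~\ref{avg}(a) to the tame function $g=\eps^{-1}\sum_{n\notin\tilde S}z_ne^{inx}$. By closedness the resonant frequencies lie in $N\Lambda_0$, where $g$ has no Fourier modes. This proves \eqref{L4}.
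\end{proof}

\subsection{Identification of the limit}
For $\tau\geq\tau_0$, \eqref{tail} and \eqref{ap2} give
\begin{equation}\label{dec}
\rho+\mathsf R+|\vartheta|+|a-a^\infty|\leq C\rho_0e^{-\gamma(\tau-\tau_0)} .
\end{equation}
Let $\Xi=\sum_{k\in\Gamma_+\setminus\Lambda}|\xi_k|^2$, so that $\Xi(\tau_0)=0$. In \eqref{L2} and \eqref{L3} we may replace $e^{i\varphi}a_n$ by $a_n^\infty$, with errors $O(\rho_0\mathsf R)$ and $O(\rho_0\mathsf R^2)$. As in Lemma~\ref{cone}, and using \eqref{L4}, we obtain
\[
\Xi'\leq-2\delta\,\Xi+C\rho_0\mathsf R^2,\qquad(\mathsf R^2-\Xi)'\geq-C\rho_0\mathsf R^2 .
\]
Integrate the first inequality from $\tau_0$ and the second from infinity. Since $0<\gamma<\delta$, the finite number $\mathsf m=\sup_{\tau\geq\tau_0}e^{2\gamma\tau}\mathsf R^2$ satisfies $\mathsf m\leq C\rho_0\mathsf m$. For small $\rho_0$ this forces $\mathsf R=0$ on $[\tau_0,\infty)$. On $[\tau_1,\tau_0]$ we have $|(\mathsf R^2)'|\lesssim\mathsf R^2$, so $\mathsf R=0$ there too.

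By \eqref{L1} and \eqref{dec}, $\vartheta=0$ and $a$ solves \eqref{3w}. The linearization of \eqref{3w} at $a^\infty$ is $b_k'=-a^\infty_{n(k)}\bar b_{k^*}$ on $\Gamma\cap\Lambda$, and zero on the other modes. It is symmetric over $\R$, and its negative eigenvalues are at most $-\delta$. By \eqref{tail} and $k_y^*=-k_y$, the vectors $a(\tau_0)$ and $a^*(\tau_0)$ have the same projection on the negative eigenspace. Integrate this component of $a-a^*$ from $\tau_0$, and the other components from infinity. We get
\[
\sup_{\tau\geq\tau_0}e^{\gamma\tau}|a-a^*|\leq C\rho_0\sup_{\tau\geq\tau_0}e^{\gamma\tau}|a-a^*|<\infty .
\]
Hence $a=a^*$. In particular $\rho=\rho^*\leq\frac12B_1e^{-\gamma\tau}$. By minimality, $\tau_1=0$ far enough along the subsequence.

The sequence was arbitrary. So, as $N,T\to\infty$, Lemma~\ref{apriori} holds on all of $[0,T]$, and locally uniformly in $\tau\geq0$,
\begin{equation}\label{conv}
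a\to a^*,\qquad\vartheta\to0,\qquad\eps^{-1}\|r\|\to0 .
\end{equation}

\subsection{Proof of Proposition~\ref{step}}
By \eqref{ap2} and \eqref{conv}, $\vartheta\to0$ uniformly on $[0,T]$. Hence $p-q\to0$ uniformly in $H^2$. Interpolating in \eqref{ap1} gives
\[
\|h\|_{H^{\sigma_0}}\lesssim\eps N^{\sigma_0}=o(1),\qquad\|h\|_{H^\sigma}\lesssim1,\qquad\|r\|_{H^\sigma}\lesssim(\eps^{-1}\|r\|)^{1-\sigma/2}.
\]
If $t$ stays bounded, then $\tau\to0$, and \eqref{conv} gives $\|h(t)\|_{H^\sigma}\to\kappa|a^*(0)|_\sigma<\eta/2$. For large $t$ the quantity $(1+t)^{-1}\|h\|_{H^\sigma}$ is small, uniformly in $N$. Therefore, for a fixed large $N$ and all large $T$,
\[
\|u(t)-q(t)\|_{H^{\sigma_0}}+\frac{\|u(t)-q(t)\|_{H^\sigma}}{1+t}\leq\frac{3\eta}4\qquad\text{for }0\leq\tau\leq T .
\]
On the same interval, $u$ is bounded in $H^2$ by \eqref{ap1}. Moreover $\|u-\tilde q\|\leq C_Ne^{-\gamma\tau}$, by \eqref{ap2} and the decay of $\rho$. These bounds are independent of $T$.

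Let $T\to\infty$ along a sequence for which $u(0)$ converges in $H^\sigma$. The limiting solution belongs to $\cX_N$ and satisfies the three bounds for all $t\geq0$. Lemma~\ref{persist} now provides the map $\cA$, with properties (b) and (c). Property (a) was checked after Lemma~\ref{new}.\qed

\appendix
\section{The one dimensional statements}

\begin{proof}[Proof of Lemma~\ref{freq}]
For $|t|\leq1$, the one dimensional flow of \eqref{gNLS} extends to a bounded holomorphic map on a small ball of the complexification of $L^2$. This follows from the contraction argument in $L^4_{t,x}$ of \cite{B93}. So the flow $\Phi^t$ in Birkhoff coordinates is holomorphic and bounded near $0$, with $z$ and $\bar z$ regarded as independent variables.

On finite dimensional coordinate subspaces, $\Phi_n^t=e^{-i\omega_nt}z_n$ near $0$. Hence $\Phi^t_n$ vanishes on the hyperplane $z_n=0$. By Cauchy's estimates, $e^{in^2t}\Phi_n^t/z_n=e^{-i\lambda_nt}$ is holomorphic and bounded on a smaller ball, uniformly in $n$ and $t$. It equals $1$ at the origin, so on a still smaller ball its logarithm is holomorphic and bounded. Since $\lambda_n$ depends only on the products $z_m\bar z_m$, the first assertion follows.

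Insert the Taylor series of $\Psi$ in \eqref{gNLS} and compare the coefficients of $z_n|z_m|^2e^{inx}$. This gives $\partial_{I_m}\lambda_n(0)=-\delta_{nm}$.

The case $s=1$ of \eqref{gain} follows from Theorem~\ref{birk}(iii). The case $s=-2$ follows by duality, because $d\Psi$ and $d\cB$ are symplectic adjoints of each other. The other cases follow by interpolation.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{exist}]
Take $S=\{1,2,4,5,6\}$. Near the origin of $\R^S$, the equation $\ell^*\cdot\lambda(I)=0$ defines a connected analytic hypersurface tangent to $I_1+I_2+I_6=I_4+I_5$. It contains arbitrarily small points with positive coordinates. The determinants in (R2) equal $\pm1$ at the origin. For $\ell\notin\Z\ell^*$, the function $\ell\cdot\lambda$ is not constant on the hypersurface. Thus (R1) and (R2) hold at almost every point of it.

For (R3) at small $I$, it suffices to show that the monomial $z_1z_2z_6\bar z_4\bar z_5$ has a nonzero coefficient $c_*$ in $\Psi$. Indeed, $Q_{\ell^*}=(c_*+O(|I|))\prod_S\sqrt{I_n}$. This monomial is resonant for NLS, so we compute $c_*$ from the modified KdV equation. In Birkhoff coordinates its flow is $\dot z_n=i(n^3+O(|I|))z_n$. The correction $O(|I|)$ does not affect monomials which contain no factor $|z_m|^2$.

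For distinct $n,n',m$, comparing the coefficients of $z_nz_{n'}\bar z_m$ in the modified KdV equation gives
\[
\big(n^3+n'^3-m^3-(n+n'-m)^3\big)\,c(n,n';m)=3(n+n').
\]
For indices in $S$ this means $c(n,n';m)=-1/((n-m)(n'-m))$. At the fifth order, $1+8+216-64-125=36$. With $n,n'$ running over $\{1,2,6\}$, we obtain
\begin{align*}
36\,c_*&=3\Big(5\sum_{n<n'}c(n,n';4)+4\sum_{n<n'}c(n,n';5)+\sum_n(9-n)\,c(4,5;n)\Big)\\
&=3\Big(\frac54+2-\frac{10}3\Big).
\end{align*}
Hence $c_*=-1/144\neq0$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{new}]
Use (R2) for the set $S$, Lemma~\ref{freq} and the implicit function theorem. The equations $\lambda_n(\tilde I)=\lambda_n(I)$, $n\in S$, determine $(\tilde I_n)_{n\in S}$ as an analytic function of the new actions $(\tilde I_{Nn})_{n\in\Lambda_0}$. This function is defined on a ball, and has a Lipschitz constant, independent of $N$. Its graph is connected and contains $I$.

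The determinants in (R2) do not vanish at $I$, so they do not vanish identically on the graph. By (R2) for the set $\tilde S$, the new frequencies are local coordinates on the graph at $I$. Hence $\ell\cdot\lambda$ is not constant on it when $\ell\in\Z^{\tilde S}$ is not supported in $S$. So (R1) and (R2) hold for almost every choice of the new actions.

Make such a choice with $\tilde I_{Nn}=\eps^2(|a_n^\infty|^2+o(1))$, and choose the initial phases as in the statement. Then $\sup_t\|\tilde q(t)-q(t)\|=O(\eps)$. For large $N$ this gives (R3) and $\|\tilde z\|<r_0$.
\end{proof}

\end{document}
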